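\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Loss}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Gt}{G^{\mathrm{tan}}}
\newcommand{\Gn}{G^{\mathrm{nor}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{One Rank at a Time: Inducing Low Rank via Deep Overparameterization}
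\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deep linear networks trained from a small initialization are observed to recover low-rank matrices from few measurements. It has been conjectured that they do so by moving from saddle to saddle and gaining one rank at a time. For depth $L\geq3$ and general losses, only the first of these moves was understood. We describe the whole trajectory, for a generic loss and almost every initial direction. As a consequence, gradient flow with vanishing Gaussian initialization recovers any rank-$r$ matrix under the restricted isometry condition $\delta_{2r}<1/3$, and hence from the optimal order of Gaussian measurements. This holds for every depth $L\geq3$, all widths at least $r$ and every condition number, without early stopping. The square loss is here multiplied by a random weight that is arbitrarily close to one and independent of the data. No weight is needed if the singular values of the target are separated. The proof follows the inactive part of the network through successive finite-time blow-ups and shows that its distribution stays absolutely continuous.
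\end{abstract}

\tableofcontents

\section{Introduction}

A network with more parameters than data can fit the data in many ways, and the training algorithm decides among them. Chou, Maly and Rauhut \cite{CMR} determined this choice for deep factorizations of vectors. They showed that gradient flow from a small initialization nearly minimizes the $\ell_1$-norm, and so recovers sparse vectors from the optimal number of measurements at every depth. They asked for a counterpart for matrices, where the factors do not commute. Experiments indicate that depth three and four work particularly well in that setting \cite{ACHL,CMRsurvey}.

We study this question. An unknown matrix $X\in\R^{n_L\times n_0}$ of rank $r$ is observed through $y=\A(X)\in\R^m$, with $\A$ linear. The square loss is
\begin{equation}\label{eq:square}
\ell_0(W)=\tfrac12|\A(W)-y|^2 .
\end{equation}
More generally, let $\ell\geq0$ be any smooth loss on $\R^{n_L\times n_0}$. A \emph{network} is a tuple $\theta=(W_1,\dots,W_L)$ with $W_j\in\R^{n_j\times n_{j-1}}$. Its product is $P(\theta)=W_L\cdots W_1$, and the overparameterized loss is $\Loss=\ell\circ P$. We consider plain gradient flow,
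\begin{equation}\label{eq:flow}
\theta_\alpha'=-\nabla\Loss(\theta_\alpha),\qquad \theta_\alpha(0)=\alpha\theta_0,\qquad W_\alpha(t):=P(\theta_\alpha(t)),
\end{equation}
as $\alpha\downarrow0$. \emph{Throughout the paper $L\geq3$.}

The matrices $W_{j+1}^\T W_{j+1}-W_jW_j^\T$ are conserved by the flow. If they vanish, the network is called \emph{balanced}, and its product follows the \emph{reduced flow} \cite{ACH}
\begin{equation}\label{eq:reduced}
W'=\Phi_WG(W),\qquad G(W):=-\nabla\ell(W),\qquad \Phi_WG:=\sum_{j=1}^L(WW^\T)^{\frac{L-j}L}\,G\,(W^\T W)^{\frac{j-1}L}.
\end{equation}
This flow preserves the manifold $\M_k$ of matrices of rank $k$ \cite{BRTW}. We do not assume that $\theta_0$ is balanced.

Li, Luo and Lyu \cite{LLL} proposed that \eqref{eq:flow} performs a greedy search over increasing ranks. Jacot, Ged, \c{S}im\c{s}ek, Hongler and Gabriel \cite{Jacot} stated this as their \emph{saddle-to-saddle conjecture}. We prove it for generic losses, at all ranks below the full one, and deduce recovery guarantees with the optimal order of measurements.

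\subsection{Main results}

We first describe the greedy search. Let $\pi_k$ denote the best rank-$k$ approximation.

\begin{definition}\label{def:greedy}
A matrix $Z\in\M_k$ is a \textbf{plateau} if it is a local minimizer of $\ell$ on $\M_k$ with positive definite Hessian (no condition if $k=0$), and $G(Z)\neq0$ has a simple largest singular value. Let $u,v$ be the corresponding singular vectors. The \textbf{exit orbit} of $Z$ is the solution $\Gamma:\R\to\M_{k+1}$ of \eqref{eq:reduced} with
\[
\Gamma(t)\to Z,\qquad \frac{\Gamma(t)-\pi_k\Gamma(t)}{|\Gamma(t)-\pi_k\Gamma(t)|}\to uv^\T\qquad\text{as }t\to-\infty .
\]
A \textbf{greedy path} of length $K$ is a sequence $Z_0=0,Z_1,\dots,Z_K$ such that, for $k<K$, the matrix $Z_k$ is a plateau of rank $k$ whose exit orbit $\Gamma_k$ converges to $Z_{k+1}$.
\end{definition}

The exit orbit exists and is unique up to a time shift (Lemma~\ref{lem:exit}). So a greedy path depends only on $\ell$ and $L$. Our first theorem says that gradient flow follows it.

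\begin{theorem}\label{thm:main}
Suppose that $\ell$ has a greedy path of length $K\geq1$ and that $n_j\geq K$ for all $j$. For Lebesgue-almost every $\theta_0$ there are numbers $0=T_0<T_1<\dots<T_K$ and times $t_k^\alpha$ with $\alpha^{L-2}t_k^\alpha\to T_{k+1}$ such that, for all $k<K$ and as $\alpha\to0$,
\begin{align}
W_\alpha(\alpha^{2-L}\tau)&\to Z_k&&\text{locally uniformly in }\tau\in(T_k,T_{k+1}),\label{eq:main1}\\
W_\alpha(t_k^\alpha+t)&\to\Gamma_k(t)&&\text{locally uniformly in }t\in\R.\label{eq:main2}
\end{align}
Suppose moreover that $\ell(Z_K)=0$ and that $\ell=e^\psi\ell_0$ with $\psi$ smooth and $\ell_0$ real analytic. Then for small $\alpha$ the limit $W_\alpha(\infty)$ exists and has zero loss, and $W_\alpha(\infty)\to Z_K$ as $\alpha\to0$.
\end{theorem}

A greedy path can break off, for instance when an exit orbit ends at a saddle of $\ell$ on $\M_{k+1}$ or loses rank in the limit. The second theorem shows that this is exceptional. Fix functions $\chi_1,\chi_2,\ldots\in C_c^\infty(\R^{n_L\times n_0})$ with $\|\chi_n\|_{C^{n+1}}\leq2^{-n}$ such that, for each ball $D$ with rational center and radius, those supported in $D$ span a $C^1$-dense subspace of $C_c^\infty(D)$. For $\varepsilon>0$ put
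\begin{equation}\label{eq:psi}
\psi=\varepsilon\sum_n\xi_n\chi_n,\qquad \xi_n\text{ independent and uniform on }[-1,1].
\end{equation}
Then $\psi$ is smooth and $\|\psi\|_{C^2}\leq\varepsilon$.

\begin{theorem}\label{thm:generic}
Let $r<\min(n_0,n_L)$. Let $\ell_0\geq0$ be real analytic, with bounded sublevel sets on the matrices of rank at most $r$. For every $\varepsilon>0$, almost surely $\ell=e^\psi\ell_0$ has a greedy path of some length $K\leq r$ such that either $\ell(Z_K)=0$, or $K=r$ and $Z_r$ is a plateau of rank $r$.
\end{theorem}

\begin{remark}
Some comments on these statements are in order.
\begin{itemize}
\item \textbf{Initialization.} Independent Gaussian entries of $\theta_0$ are covered with probability one. Only the waiting times are random in the limit.
\item \textbf{Width.} The hidden layers may be arbitrarily wide, so the architecture need not restrict the rank.
\item \textbf{Parameters.} The networks $\theta_\alpha$ become balanced as $\alpha\to0$, and a balanced network is determined by its product up to rotations of the hidden layers. Thus \eqref{eq:main2} is the convergence conjectured in \cite{Jacot}, up to such rotations.
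\item \textbf{The weight.} The factor $e^\psi$ is drawn once. It does not depend on $\alpha$ or on time, and it leaves the set of exact solutions unchanged. Its only role is to remove coincidences.
\end{itemize}
\end{remark}

\subsection{Application to matrix sensing}

The restricted isometry constant $\delta_s$ of $\A$ is the least $\delta$ with $(1-\delta)|W|^2\leq|\A(W)|^2\leq(1+\delta)|W|^2$ whenever $\rank W\leq s$. A normalized Gaussian operator has $\delta_s\leq\delta$ with high probability if $m\gtrsim\delta^{-2}s(n_0+n_L)$, see \cite{CP,SZ}. In this subsection $\ell_0$ is the square loss \eqref{eq:square}, $1\leq r=\rank X<\min(n_0,n_L)$, and all widths are at least $r$.

\begin{corollary}\label{cor:rip}
Let $\delta_{2r}<1/3$ and $0<\varepsilon\leq c\,(1/3-\delta_{2r})(1+|y|)^{-2}$, where $c>0$ is an absolute constant. Let $\ell=e^\psi\ell_0$ with $\psi$ from \eqref{eq:psi}. Then almost surely, for almost every $\theta_0$,
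\begin{equation}\label{eq:recovery}
\lim_{\alpha\to0}\ \lim_{t\to\infty}W_\alpha(t)=X .
\end{equation}
\end{corollary}

Hence $m\gtrsim r(n_0+n_L)$ Gaussian measurements suffice, whatever the depth $L\geq3$ and the singular values $\sigma_1\geq\dots\geq\sigma_r>\sigma_{r+1}=0$ of $X$. This is the order of the number of degrees of freedom. If the singular values are distinct, we can also treat the square loss itself.

\begin{theorem}\label{thm:square}
Let $\ell=\ell_0$ and suppose that
\[
\delta_{2r+1}<\frac\gamma6,\qquad \gamma:=\min_{1\leq k\leq r}\frac{\sigma_k-\sigma_{k+1}}{(\sigma_k^2+\dots+\sigma_r^2)^{1/2}} .
\]
Then $\ell$ has a greedy path of length $r$, in which $Z_k$ is the unique minimizer of $\ell$ among matrices of rank at most $k$. In particular, \eqref{eq:recovery} holds for almost every $\theta_0$.
\end{theorem}

If $\sigma_{k+1}\leq(1-g)\sigma_k$ for all $k$, then $\gamma\geq g^{3/2}$. So $m\gtrsim g^{-3}r(n_0+n_L)$ suffices, again for any condition number. Both results are proved in Appendix~\ref{sec:appendix}. For the unweighted loss and clustered singular values, the optimal order remains open.

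\subsection{Related work}

Gunasekar et al.\ \cite{Gunasekar} conjectured that small initialization selects the solution of least nuclear norm. They proved this for commuting measurements, and \cite{ACHL} extended that result to deeper networks. Deep factorization of a fully observed matrix is analyzed in \cite{CGMR}. The works \cite{ACHL,RC,LLL} give evidence that in general the bias is towards low rank and not towards a norm.

The closest papers are \cite{LLL,Jacot}, to which the greedy search and the exit orbit are due. For $L\geq3$, the first treats the initial stage under balanced initialization. The second treats the initial stage under Gaussian initialization, with probability one for $L=3$ and at least $1/2$ for $L>3$. Early stages of homogeneous networks are studied in \cite{KH,BSJ}. The passage to a flow on the sphere in Lemma~\ref{lem:blowup} follows this line of work. The obstacle at later stages is that the flow might reach a saddle along an exceptional direction, so one has to know what is left of the initial randomness. Full saddle-to-saddle descriptions are available for diagonal networks \cite{PF,Zhao}.

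For $L=2$, recovery by overparameterized gradient descent is proved in \cite{LMZ,SS,SSX}, and incremental learning in \cite{Jin}. These results use early stopping and need $\delta\lesssim r^{-1/2}$, hence $m\gtrsim r^2(n_0+n_L)$, with further factors of the condition number. St\"oger and Zhu \cite{SZ} obtain linear dependence on $r$ for $L=2$ with spectral initialization and known rank. We know of no earlier recovery guarantee under restricted isometry for \eqref{eq:flow} with $L\geq3$ and unrestricted width. The absence of spurious local minimizers for $\delta_{2r}<1/3$, which enters Corollary~\ref{cor:rip}, is a known type of result, cf.\ \cite{HLB}. The perturbation in Section~\ref{sec:generic} is modeled on the Kupka--Smale theorem \cite{PdM}.

\subsection{Outline}

Section~\ref{sec:balanced} studies the reduced flow. Section~\ref{sec:general} passes to unbalanced networks and proves Theorem~\ref{thm:main}. Section~\ref{sec:generic} proves Theorem~\ref{thm:generic}, and Section~\ref{sec:summary} lists open problems.

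\subsection{Notation}

We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for the spectral norm, and $\sigma_i(\cdot)$ for singular values. A \emph{frame} of a subspace is a matrix whose columns form an orthonormal basis of it. At $Z\in\M_k$ every matrix splits as $G=\Gt+\Gn$ into parts tangent and normal to $\M_k$. If $U,V$ are frames of the orthogonal complements of the column and row space of $Z$, then $\Gn=UG^\perp V^\T$ with $G^\perp:=U^\T GV$. For networks of any size we put
\[
f_G(\theta)=\ip G{P(\theta)},\qquad \Delta(\theta)=\max_j|W_{j+1}^\T W_{j+1}-W_jW_j^\T| .
\]
Thus \eqref{eq:flow} reads $\theta'=\nabla f_G(\theta)$ with $G=G(P(\theta))$, and $\Delta(\theta_\alpha(t))=\alpha^2\Delta(\theta_0)$. Since $\Loss\geq0$, solutions exist for all positive times.

\section{Balanced Case}\label{sec:balanced}

This section constructs exit orbits and proves that the reduced flow almost never loses rank in the limit. Call $\ell$ \emph{$r$-nondegenerate} if, at each critical point $Z$ of $\ell$ on $\M_k$ with $k\leq r$ and $\ell(Z)>0$, the Hessian on $\M_k$ is invertible and $G(Z)^\perp$ has full rank and distinct singular values.

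\begin{theorem}\label{thm:balanced}
Let $\ell_0$ and $r$ be as in Theorem~\ref{thm:generic}, let $\psi$ be smooth and bounded, and let $\ell=e^\psi\ell_0$ be $r$-nondegenerate. For $1\leq n\leq r$, almost every orbit of \eqref{eq:reduced} in $\M_n$ converges to a zero of $\ell$ or to a plateau of rank $n$.
\end{theorem}

We use four standard facts.
\begin{itemize}
\item[(F1)] For a $C^1$ vector field, the points whose orbits converge to an equilibrium with an eigenvalue of positive real part form a null set. This follows from the center-stable manifold theorem \cite[Theorem III.7]{Shub} and a countable covering.
\item[(F2)] Suppose that all nonzero eigenvalues at an equilibrium of a smooth vector field have negative real part. Then in suitable local $C^3$ coordinates the system reads $x'=g(x)$, $z'=\Lambda(x,z)z$, where $\Lambda(0,0)$ carries the nonzero eigenvalues \cite[Chapter 5]{Shilnikov}. The set $\{z=0\}$ is a center manifold. It contains the nearby equilibria and the orbits that tend to the equilibrium as $t\to-\infty$.
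\item[(F3)] An analytic function $h$ satisfies $|\nabla h|\gtrsim|h-h(x_*)|^\vartheta$ near any point $x_*$, for some $\vartheta<1$. Its gradient flow on a compact analytic manifold converges \cite{Loj}.
\item[(F4)] If $\Lambda$ has no eigenvalue on the imaginary axis, then a solution of $w'=(\Lambda+o(1))w+O(1)$ that grows more slowly than every exponential is bounded \cite{Coppel}.
\end{itemize}
We also note that $\Phi_W$ is diagonal in the basis $u_iv_j^\T$ given by a full singular value decomposition of $W$. It is positive definite on the tangent space at $W$, it vanishes on the normal space, and its eigenvalue at $u_iv_i^\T$ is $L\sigma_i(W)^{2-2/L}$.

\begin{lemma}\label{lem:zero}
Let $\ell=e^\psi\ell_0$ with $\psi$ smooth and $\ell_0\geq0$ analytic, and let $\Loss(\theta_*)=0$. For each $\eta>0$, a solution of $\theta'=-\nabla\Loss(\theta)$ that comes close enough to $\theta_*$ stays within distance $\eta$ of $\theta_*$ and converges to a zero of $\Loss$.
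\end{lemma}
\begin{proof}
Apply (F3) to $\ell_0\circ P$. Differentiating the weight adds only $O(\Loss)$ to the gradient, so $|\nabla\Loss|\gtrsim\Loss^\vartheta$ near $\theta_*$. There $|\theta'|\lesssim-(\Loss^{1-\vartheta})'$, and the remaining length of the orbit is $O(\Loss^{1-\vartheta})$. The limit is a critical point near $\theta_*$, hence a zero.
\end{proof}

\subsection{Coordinates near a critical point}

Let $Z_*$ be a critical point of $\ell$ on $\M_k$ with invertible Hessian. Choose the frames $U,V$ smoothly in $Z\in\M_k$ near $Z_*$, and set $G_*=G(Z_*)^\perp$. Matrices of rank $k+p$ near $Z_*$ can be written as
\[
W=Z+\rho^L\,UHV^\T,\qquad Z=\pi_kW,\quad\rho>0,\quad H\in\Sigma_p:=\Big\{H:\rank H=p,\ \sum_i\sigma_i(H)^{2/L}=1\Big\}.
\]
Put $F_G(H)=\Phi_HG-L\ip GHH$. In the metric $\ip\cdot{\Phi_H^{-1}\cdot}$ the gradient of $\sum_i\sigma_i(H)^{2/L}$ is $2H$. Therefore $F_G$ is the gradient of $\ip G\cdot$ on $\Sigma_p$ in this metric.

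\begin{lemma}\label{lem:coordinates}
In these coordinates the reduced flow is
\begin{equation}\label{eq:coordinates}
Z'=J\,\Gt,\qquad H'=\rho^{L-2}F_{G^\perp}(H)+\Omega Z',\qquad\rho'=\rho^{L-1}\ip{G^\perp}H,
\end{equation}
where $G=G(W)$ is split at $Z$, the linear maps $J,\Omega$ are bounded, and $J\to\Phi_{Z_*}$ as $W\to Z_*$. The system extends smoothly across $\rho=0$.

Suppose that $Z_*$ is a local minimizer on $\M_k$ and $F_{G_*}(H_*)=0$ for some $H_*\in\Sigma_p$. Then (F2) applies at $(Z_*,H_*,0)$. On the center manifold we have $(H,\rho)'=\rho^{L-2}Y(H,\rho)$, where $Y$ is $C^1$, vanishes at $(H_*,0)$, and has the derivative $\diag(DF_{G_*}(H_*),\ip{G_*}{H_*})$ there.
\end{lemma}
\begin{proof}
The map $\Phi_W$ preserves the normal space at $Z$, on which $D\pi_k(W)$ vanishes. This gives the first equation, with $J=D\pi_k(W)\Phi_W$. The matrix $M=U^\T WV=\rho^LH$ satisfies
\[
M'=\Phi_MG^\perp+U'^\T UM+MV^\T V' .
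\]
The last two terms are infinitesimal rotations that depend linearly on $Z'$. Thus $(\rho^2)'=2\ip{G^\perp}M$, and the other two equations follow. Smoothness follows from $(WW^\T)^{i/L}=(ZZ^\T)^{i/L}+\rho^{2i}U(HH^\T)^{i/L}U^\T$ for $i\geq1$, and the same formula for $W^\T W$.

At $(Z_*,H_*,0)$ the linearization vanishes on the $(H,\rho)$-directions, because $L\geq3$. Its $Z$-block is $\Lambda=-\Phi_{Z_*}\mathrm{Hess}\,\ell(Z_*)$, which has negative eigenvalues at a local minimizer. The center manifold is therefore a graph $Z=h(H,\rho)$ with $Dh(H_*,0)=0$. Substituting $Z'=Dh\,(H,\rho)'$ in \eqref{eq:coordinates} gives the claim, with $Y=(I-(\Omega Dh,0))^{-1}(F_{G^\perp}(H),\rho\ip{G^\perp}H)$.
\end{proof}

\begin{lemma}\label{lem:exit}
Every plateau has an exit orbit, and it is unique up to a time shift. Its column and row spaces describe curves of finite length as $t\to-\infty$.
\end{lemma}
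\begin{proof}
Take $p=1$ and let $H_*$ be the product of the top singular vectors of $G_*$. This is a nondegenerate maximizer of $\ip{G_*}\cdot$ on $\Sigma_1$, with positive value. So $(H_*,0)$ is a hyperbolic zero of $Y$. Its unstable manifold is a $C^1$ arc tangent to the $\rho$-axis, and the half in $\{\rho>0\}$ is an exit orbit. Conversely, an exit orbit tends to $(Z_*,H_*,0)$ as $t\to-\infty$. By (F2) it lies on the center manifold, and hence on this arc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
All orbits are bounded. If the loss tends to zero, apply Lemma~\ref{lem:zero} to a balanced factorization. Otherwise each limit point has positive loss and satisfies $\ip G{\Phi_WG}=0$, so it is critical on some $\M_k$ with $k\leq n$. There are countably many such points and the limit set is connected. Hence the orbit converges to one of them, $Z_*$. If $k=n$, then by (F1) we may assume that $Z_*$ is a local minimizer, hence a plateau. It remains to show that the orbits with $k<n$ form a null set. We use \eqref{eq:coordinates} with $p=n-k$.

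\emph{The variable $H$ converges in $\Sigma_p$.} In a chart $z$ centered at $Z_*$ we have $z'=\Lambda z+o(|z|)+O(\rho^L)$, where $\Lambda$ has real nonzero eigenvalues. Since $(\log\rho)'\to0$, (F4) applies to $z/\rho^L$ and gives $|z|+|z'|\lesssim\rho^L$. Introduce the time $d\omega=\rho^{L-2}dt$. It tends to infinity, since $\rho\to0$ and $d\log\rho/d\omega$ is bounded. In this time
\[
dH/d\omega=F_{G_*}(H)+o(1).
\]
The field $F_{G_*}$ is continuous on the compact closure $\overline\Sigma_p$. Write $H=\sum_is_i^Lu_iv_i^\T$ with $s_i>0$, and $g_i=u_i^\T G_*v_i$. As $\sum_is_i^2=1$,
\[
\ip{G_*}{\Phi_HG_*}\geq L\sum_is_i^{2L-2}g_i^2\geq L\ip{G_*}H^2 .
\]
So $\ip{G_*}{F_{G_*}(H)}\geq0$. Equality holds exactly at the zeros of $F_{G_*}$, which are characterized by
\begin{equation}\label{eq:zeros}
G_*v_i=g_iu_i,\qquad G_*^\T u_i=g_iv_i,\qquad s_i^{L-2}g_i=\ip{G_*}H\qquad\text{for all }i.
\end{equation}
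Since $G_*$ has full rank, no $g_i$ in \eqref{eq:zeros} vanishes. Since its singular values are distinct, there are finitely many zeros in $\overline\Sigma_p$.

Outside any neighborhood of the zeros, $\ip{G_*}H$ eventually increases at a rate bounded below. It can therefore cross a level that contains no zero only upwards, and so it converges. As $dH/d\omega$ is bounded, $H$ then approaches the set of zeros, and hence a single zero $H_*$. The value $\lambda=\ip{G_*}{H_*}$ is nonzero, and it is negative because $\rho\to0$. Thus $\rho\asymp t^{-1/(L-2)}$. On the other hand, \eqref{eq:reduced} shows that $\sigma_n(W)^{2/L-1}$ has bounded derivative. So $\sigma_n(W)\gtrsim\rho^L$, and $H_*$ has rank $p$.

\emph{The limit is unstable.} If $Z_*$ is not a local minimizer, then $\Lambda$ has a positive eigenvalue and (F1) applies to \eqref{eq:coordinates}. Suppose that it is one. All $g_i$ are negative, and $n_L-k\geq2$. Let $R_\phi$ be the rotation by the angle $\phi$ in a plane containing $u_1$. Then
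\[
\ip{G_*}{R_\phi H_*}=\sum_is_i^Lg_i\ip{u_i}{R_\phi u_i}
\]
has positive second derivative at $\phi=0$. Hence $DF_{G_*}(H_*)$ has a positive eigenvalue. The projection $(x,z)\mapsto x$ in (F2) maps the end of our orbit to an exponentially close orbit on the center manifold. The latter has $\rho>0$ and converges to $(H_*,0)$, so it lies in a null set by (F1) applied to $Y$. Preimages of null sets under this projection and under the flow are null. There are countably many pairs $(Z_*,H_*)$, and the theorem follows.
\end{proof}

\section{General Case}\label{sec:general}

We split a network into an active part of rank $k$ and a small remainder, its \emph{tail}. On a plateau the tail is a network of size $\alpha$ that follows a homogeneous equation. One of its directions blows up and becomes active. We will show that the other directions keep size $\alpha$ and inherit an absolutely continuous distribution, so that the argument can be repeated.

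\subsection{Splitting a network}

Suppose that $W=P(\theta)$ has $\sigma_k(W)>\sigma_{k+1}(W)$, and let $Z=\pi_kW$. Let $E_0$ be the row space of $Z$ and $E_j=W_jE_{j-1}$. With respect to the decompositions $E_j\oplus E_j^\perp$,
\[
W_j=\begin{pmatrix}A_j&C_j\\0&B_j\end{pmatrix},\qquad W=\begin{pmatrix}A_L\cdots A_1&0\\0&P(B)\end{pmatrix}.
\]
Here $B_j=Q_j^\T W_jQ_{j-1}$ for frames $Q_j$ of $E_j^\perp$. We call $B=(B_1,\dots,B_L)$ the \emph{$k$-tail} of $\theta$, and $(U,V)=(Q_L,Q_0)$ the \emph{outer frames}. The $0$-tail is $\theta$ itself. The $(k+1)$-tail is the $1$-tail of the $k$-tail.

Along a curve, frames are \emph{parallel} if $Q_j^\T Q_j'=0$. Equivalently $Q_j'=\Pi_j'Q_j$, where $\Pi_j$ is the orthogonal projection onto $E_j^\perp$. This transport is a linear isometry. It moves a frame by at most a constant times the length of the curve of subspaces.

\begin{lemma}\label{lem:split}
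Let $\cC$ be a compact set of balanced networks whose products have rank $k$. The following holds near $\cC$, with constants depending only on $\cC$.
\begin{itemize}
\item[(a)] $\max_j|C_j|+\Delta(B)\lesssim\Delta(\theta)$.
\item[(b)] For any matrix $G$, split at $Z$, we have $|\nabla f_{\Gt}(\theta)|\asymp|\Gt|$ and $|\nabla f_{\Gn}(\theta)|\lesssim|G||B|^{L-1}$.
\item[(c)] If $\theta'=\nabla f_{G(t)}(\theta)+e(t)$, then in parallel frames
\begin{equation}\label{eq:tail}
B'=\nabla f_{G^\perp}(B)+O\big(\Delta(\theta)|\theta'|+|e|\big).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
On $\cC$ we have $B_j=0$ and $C_j=0$, and $A_j$ is invertible. So near $\cC$ the spaces $E_j$ depend smoothly on $\theta$, the $A_j^{-1}$ are bounded, and $B$ is small. We use subscripts such as ${>}j$ and ${<}j$ for the partial products $W_L\cdots W_{j+1}$ and $W_{j-1}\cdots W_1$ and for their blocks. Since $W$ is block diagonal,
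\begin{equation}\label{eq:offdiag}
A_{\geq j}C_{<j}+C_{\geq j}B_{<j}=0 .
\end{equation}

(a) The upper right block of $W_{j+1}^\T W_{j+1}-W_jW_j^\T$ is $A_{j+1}^\T C_{j+1}-C_jB_j^\T$. Together with \eqref{eq:offdiag} for $j=2$, this gives $\max|C_j|\lesssim\Delta(\theta)+|B|\max|C_j|$, and the last term can be absorbed. The lower right block is $C_{j+1}^\T C_{j+1}+B_{j+1}^\T B_{j+1}-B_jB_j^\T$, which bounds $\Delta(B)$.

(b) The $j$-th component of $\nabla f_G(\theta)$ is
\begin{equation}\label{eq:gradient}
W_{>j}^\T GW_{<j}^\T=\begin{pmatrix}A_{>j}^\T&0\\C_{>j}^\T&B_{>j}^\T\end{pmatrix}\begin{pmatrix}G_{11}&G_{12}\\G_{21}&G^\perp\end{pmatrix}\begin{pmatrix}A_{<j}^\T&0\\C_{<j}^\T&B_{<j}^\T\end{pmatrix}.
\end{equation}
For $j=1$ its first block row is $A_{>1}^\T(G_{11},G_{12})$, and for $j=L$ its first block column similarly controls $G_{21}$. This gives the first claim. For $G=\Gn$, each nonzero block contains $B_{>j}$ and one of $B_{<j},C_{<j}$. By \eqref{eq:offdiag}, $|C_{<j}|\lesssim|B|^{j-1}$, which gives the second claim.

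(c) We have $B_j'=Q_j^\T W_j'Q_{j-1}+Q_j'^\T W_jQ_{j-1}+Q_j^\T W_jQ_{j-1}'$. The columns of $Q_j'$ lie in $E_j$. So the third term vanishes and the second is $O(|C_j||\theta'|)$. By \eqref{eq:gradient}, the first is
\[
B_{>j}^\T G^\perp B_{<j}^\T+C_{>j}^\T G_{12}B_{<j}^\T+O(|e|).
\]
As in (b), $|G_{12}|\lesssim|\nabla f_G(\theta)|\leq|\theta'|+|e|$. Now use (a).
\end{proof}

The error in \eqref{eq:tail} is proportional to the speed of the network. Its integral is thus controlled by the length of the orbit, however long the time interval is. The next lemma bounds this length.

\begin{lemma}\label{lem:plateau}
Let $Z_*$ be a plateau of rank $k$ and $\cC$ the set of its balanced factorizations. Put $\zeta=(\ell(Z)-\ell(Z_*))^{1/2}\asymp|Z-Z_*|$. Near $\cC$, solutions of $\theta'=-\nabla\Loss(\theta)$ satisfy, for some $c>0$,
\begin{equation}\label{eq:plateau}
\zeta'\leq-c\zeta+O(|B|^{L-1}),\qquad|\theta'|\lesssim\zeta+|B|^{L-1}.
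\end{equation}
\end{lemma}
\begin{proof}
Let $g$ be the tangential part of $G(Z)$ at $Z$, so that $|g|\asymp\zeta$. Since $|W-Z|\lesssim|B|^L$, Lemma~\ref{lem:split}(b) gives $\theta'=\nabla f_g(\theta)+O(|B|^{L-1})$ and $|\nabla f_g(\theta)|\asymp\zeta$. The map $D\pi_k(W)$ differs by $O(|B|^L)$ from the projection onto the tangent space at $Z$. Hence
\[
(\zeta^2)'=-\ip g{Z'}=-\ip{\nabla f_g(\theta)}{\theta'}+O(\zeta|B|^L)\leq-2c\zeta^2+O(\zeta|B|^{L-1}).\qedhere
\]
\end{proof}

\subsection{Blow-up of the tail}

Fix a matrix $G\neq0$ with a simple top singular pair $u,v$, and frames $U^+,V^+$ of $u^\perp,v^\perp$. For networks $b$ with arbitrary positive widths consider
\begin{equation}\label{eq:homogeneous}
b'=\nabla f_G(b).
\end{equation}
Put $\hat b=b/|b|$, $\rho=1/|b|$ and $d\omega=|b|^{L-2}dt$. By homogeneity
\begin{equation}\label{eq:sphere}
d\hat b/d\omega=\nabla f_G(\hat b)-Lf_G(\hat b)\hat b,\qquad d\rho/d\omega=-Lf_G(\hat b)\rho .
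\end{equation}
The first equation is gradient ascent for $f_G$ on the unit sphere. Let $\cS$ be the set of networks $b_j=L^{-1/2}e_je_{j-1}^\T$ with unit vectors $e_j$, where $e_0=v$ and $e_L=u$.

\begin{lemma}\label{lem:blowup}
\begin{itemize}
\item[(a)] The set $\cS$ is a manifold of critical points of $f_G$ on the sphere. There $f_G>0$, and the Hessian is negative definite in the directions normal to $\cS$.
\item[(b)] For almost every $b(0)$, the solution of \eqref{eq:homogeneous} blows up in finite time and $\hat b$ converges to a point of $\cS$. In convergent frames, with outer frames tending to $(U^+,V^+)$, the $1$-tail of $b$ has a finite limit $b^+$.
\item[(c)] If $\mathcal N$ is a null set of networks that is invariant under rotations of the hidden layers, then $\{b(0):b^+\in\mathcal N\}$ is null.
\end{itemize}
\end{lemma}
\begin{proof}
(a) At $b_*\in\cS$ we have $\nabla f_G(b_*)=\lambda b_*$ with $\lambda=L^{1-L/2}\|G\|$. Write a variation of the $j$-th layer as
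\[
x_je_je_{j-1}^\T+p_je_{j-1}^\T+e_jq_{j-1}^\T+N_j,\qquad p_j,q_j\perp e_j,\qquad N_j:e_{j-1}^\perp\to e_j^\perp .
\]
Since $L\geq3$, the quadratic part of $f_G$ is
\[
\lambda\Big(\sum_{i<j}x_ix_j+\sum_{j=1}^{L-1}\ip{p_j}{q_j}+\frac{p_L^\T Gq_0}{\|G\|}\Big).
\]
The Hessian on the sphere is $\nabla^2f_G(b_*)-\lambda I$, restricted to $\sum_jx_j=0$. Its eigenvalues are $-2\lambda$ on the $x_j$ and on $p_j=-q_j$, and $-\lambda$ on the $N_j$. It is negative definite on $(p_L,q_0)$, because $\sigma_2(G)<\|G\|$. It vanishes on the directions $p_j=q_j$ with $0<j<L$, which are tangent to $\cS$.

(b) The field $\nabla f_G$ is divergence free, since $f_G$ is affine in each entry. The points whose forward orbits stay in a given closed ball form a compact set. The time-one map sends this set into itself and preserves volume, so it preserves the integral of $f_G$ over the set. But $f_G$ increases strictly off its critical set, which is null. Thus almost every orbit is unbounded.

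By (F3), $\hat b$ converges to a point $b_*$ with $\nabla f_G(b_*)=\lambda b_*$, where $\lambda=Lf_G(b_*)$. For an unbounded orbit $\lambda\geq0$ by \eqref{eq:sphere}, and $b_*$ is balanced because $\Delta(\hat b)=\rho^2\Delta(b(0))$. So $b_{*j}=\sum_is_ie_{j,i}e_{j-1,i}^\T$ with $s_i>0$ and orthonormal systems $(e_{j,i})_i$. We may move each $u_i=e_{L,i}$ and $v_i=e_{0,i}$ on its unit sphere without changing the norm, and then $f_G=\sum_is_i^Lu_i^\T Gv_i$.

By criticality, $(u_i,v_i)$ is a singular pair of $G$ with value $\lambda s_i^{2-L}\geq0$. If this value is below $\|G\|$, then $u_i\perp u$ and $v_i\perp v$. Rotating the pair towards $(u,v)$ then increases $f_G$ to second order. By (F1) this occurs only for a null set of orbits. As the top singular value is simple, in all other cases there is just one index $i$, and $b_*\in\cS$. By (a) the convergence is exponential in $\omega$. Also $\rho$ decays exponentially, so the total time $\int\rho^{L-2}d\omega$ is finite.

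Next split $\hat b$ with $k=1$, using frames that depend smoothly on $\hat b$ near $b_*$ and whose outer members equal $(U^+,V^+)$ on $\cS$. Let $y_1$ be the tail and $y_2=(C_2,\dots,C_L)$. To first order at a point of $\cS$, these are $(N_j)_j$ and $(q_j-p_j)_{0<j<L}$. So $y=(y_1,y_2)$ can be completed to local coordinates $(x,y)$ on the sphere. The set $\{y=0\}$ consists of the networks with one neuron in each hidden layer, and it is invariant. Hence $dy/d\omega=M(x,y)y$ with $M$ smooth, and $M=\diag(-\lambda,-2\lambda)$ on $\cS$ by the computation in (a).

Put $Y=y/\rho$, so that $Y_1$ is the tail of $b$. Then
\begin{equation}\label{eq:Y}
dY/d\omega=\big(M(x,\rho Y)+Lf_G(x,\rho Y)\big)Y .
\end{equation}
Along our orbit the coefficient is $\diag(0,-\lambda)+O(e^{-c\omega})$. Thus $Y_2\to0$ and $Y_1$ has a limit $b^+$.

(c) The system for $(\rho,x,Y)$ extends smoothly across $\rho=0$. It has the manifold of equilibria
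\[
\mathcal E=\{\rho=0,\ (x,0)\in\cS,\ Y_2=0\}.
\]
At these points the linearization is block triangular in the order $(\rho,x,Y)$. By (a), \eqref{eq:sphere} and \eqref{eq:Y}, it has the eigenvalue $0$ with multiplicity $\dim\mathcal E$, and all other eigenvalues are negative. So $\mathcal E$ is the center manifold in (F2), and the map sending a nearby point to its limit in $\mathcal E$ is a submersion. As $Y_1$ is part of a coordinate system on $\mathcal E$, the map to $b^+$ is a submersion too. Hence the preimage of $\mathcal N$ is null near each point of $\mathcal E$. Cover all limits by countably many such neighborhoods and pull back by the flow.
\end{proof}

\subsection{From plateau to plateau}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first fix outer frames $(U_k,V_k)$ at each $Z_k$ with $k<K$, starting from identity matrices. Given them, apply Lemma~\ref{lem:blowup} to $G_k=U_k^\T G(Z_k)V_k$ and the widths $n_j-k$. If $k+1<K$, define $(U_{k+1},V_{k+1})$ as the parallel transport of $(U_kU^+,V_kV^+)$ along the whole orbit $\Gamma_k$. This is possible by Lemma~\ref{lem:exit} and because $\Gamma_k$ converges exponentially to $Z_{k+1}$. These frames do not depend on $\theta_0$.

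Put $b_0=\theta_0$ and $b_{k+1}=b_k^+$, where the blow-up is taken for $G_k$. Each $b_k$ is defined up to rotations of the hidden layers. By Lemma~\ref{lem:blowup}(c) and backward induction, for almost every $\theta_0$ the conclusion of Lemma~\ref{lem:blowup}(b) holds for all of $b_0,\dots,b_{K-1}$. Fix such a $\theta_0$, and let $T_{k+1}-T_k$ be the blow-up time of $b_k$. Constants may depend on $\theta_0$ from now on. Let $\cC_k$ be the set of balanced factorizations of $Z_k$. We prove the following statement by induction on $k<K$.

\begin{quote}
$(\mathrm H_k)$ There are times $t_0=t_0(\alpha)$ with $\alpha^{L-2}t_0\to T_k$ and $\dist(\theta_\alpha(t_0),\cC_k)\to0$. In suitable frames, whose outer members tend to $(U_k,V_k)$, the $k$-tail satisfies $B(t_0)/\alpha\to b_k$.
\end{quote}
For $k=0$ take $t_0=0$. Assume $(\mathrm H_k)$, transport the frames in parallel, and write $\theta=\theta_\alpha$. Let $b(\tau)$ solve \eqref{eq:homogeneous} for $G_k$ with $b(0)=b_k$.

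\medskip
\emph{Step 1: the plateau.} Fix $\tau_1<T_{k+1}-T_k$ and let $M=1+\max_{[0,\tau_1]}|b|$. Consider times up to $t_0+\alpha^{2-L}\tau_1$, for as long as $|B|\leq M\alpha$ and $\theta$ is near $\cC_k$. Integrating \eqref{eq:plateau} gives
\[
\int|\theta'|\,dt\lesssim\zeta(t_0)+M^{L-1}\tau_1\alpha=o(1).
\]
So $\theta$ and the frames move by $o(1)$, and $G^\perp=G_k+o(1)$. The error in \eqref{eq:tail} has integral $o(\alpha^2)$. Gronwall's inequality now gives
\[
\alpha^{-1}B(t_0+\alpha^{2-L}\tau)\to b(\tau)\qquad\text{uniformly on }[0,\tau_1],
\]
and in particular the two conditions persist. This proves \eqref{eq:main1}.

\medskip
\emph{Step 2: the escape.} Let $R$ be large and $s$ small. Constants in this step depend on neither. Choose $\tau_1$ with $|b(\tau_1)|=R$ and put $t_1=t_0+\alpha^{2-L}\tau_1$. Write $\hat B=B/|B|$, and let $B^+$ be the $1$-tail of $B$. By Step 1 and Lemma~\ref{lem:blowup}(b) there are numbers $\eta_R\geq1/R$, with $\eta_R\to0$, such that at time $t_1$ and for small $\alpha$
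\[
d:=\dist(\hat B,\cS)\leq\eta_R,\qquad|B^+/\alpha-b_{k+1}|\leq\eta_R,
\]
and the outer frames of $B^+$ are within $\eta_R$ of $(U^+,V^+)$. By \eqref{eq:plateau}, the contribution of $\zeta(t_0)$ has decayed exponentially in $\alpha^{2-L}$, so $\zeta(t_1)\lesssim|B(t_1)|^{L-1}$. After rotating the outer frames of $B$ by $o(1)$, we may assume that at $t_1$ they are within $O(\zeta(t_1))$ of $(U_k,V_k)$.

Let $t_2$ be the first time after $t_0$ at which $|B|=s$, and let $\omega(t)=\int_{t_1}^t|B|^{L-2}$. We claim that on $[t_1,t_2]$
\begin{equation}\label{eq:escape}
|B|'\asymp|B|^{L-1},\qquad\zeta+|\theta'|\lesssim|B|^{L-1},\qquad d\lesssim\eta_Re^{-c\omega}+|B| .
\end{equation}
To see this, assume that up to some time $\theta$ is near $\cC_k$, that $d$ and $|G^\perp-G_k|$ are below a small constant, and that $\zeta\leq M_1|B|^{L-1}$ for a large constant $M_1$. Then \eqref{eq:plateau} and \eqref{eq:tail} give
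\[
B'=\nabla f_{G^\perp}(B)+e,\qquad|e|\lesssim\alpha^2|B|^{L-1}.
\]
Since $f_{G_k}>0$ on $\cS$, we get $|B|'\asymp|B|^{L-1}$. As $|B|$ increases, \eqref{eq:plateau} yields $\zeta\leq\frac12M_1|B|^{L-1}$. Moreover $\int_{t_1}^t|\theta'|\lesssim|B(t)|$. So the outer frames stay within $O(|B|)$ of $(U_k,V_k)$, and $|G^\perp-G_k|\lesssim|B|$. Therefore $\hat B$ solves the first equation of \eqref{eq:sphere}, for $G_k$, up to $O(|B|)$. Lemma~\ref{lem:blowup}(a) shows that the $\omega$-derivative of $d$ is at most $-cd+O(|B|)$, which gives the bound on $d$. For small $s$ and large $R$ all assumptions have been strictly improved, and \eqref{eq:escape} follows by continuity.

We draw three consequences. First, $t_2-t_1\asymp(R\alpha)^{2-L}$ for small $\alpha$. Since $t_2$ does not depend on $R$, this gives $\alpha^{L-2}t_2\to T_{k+1}$.

Second, the curve $\hat B$ has length $O(\int(d+|B|)\,d\omega)=O(\eta_R+s)$. We transport the frames of $B^+$ in parallel. Then at time $t_2$ the outer frames of the $(k+1)$-tail $B^+$ of $\theta$ are within $O(\eta_R+s)$ of $(U_kU^+,V_kV^+)$.

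Third, apply Lemma~\ref{lem:split}(c) to $B$, with $k=1$ and $\cC=\cS$, after scaling $B$ to unit norm at the given instant. Since $\Delta(B)\lesssim\alpha^2$,
\[
|(B^+)'|\lesssim|B^+|^{L-1}+\alpha^2|B|^{-2}|B'|+|e| .
\]
While $|B^+|\leq(|b_{k+1}|+1)\alpha$, the three terms have integrals $O(\alpha R^{2-L})$, $O(\alpha/R)$ and $O(\alpha^2)$. So this bound persists, and because $L\geq3$,
\begin{equation}\label{eq:frozen}
|B^+/\alpha-b_{k+1}|\lesssim\eta_R\qquad\text{on }[t_1,t_2].
\end{equation}

\emph{Step 3: the transition.} Every sequence $\alpha\to0$ has a subsequence along which $\theta_\alpha(t_2+\cdot)$ converges, locally uniformly on $\R$, to a balanced solution. By \eqref{eq:frozen} its $(k+1)$-tail vanishes, so its product has rank $k+1$. For fixed $t\leq0$ we have $\omega(t_2+t)\asymp\log(1/\alpha)\to\infty$. So by \eqref{eq:escape} the limit has $|B|\to0$ as $t\to-\infty$, and $\zeta+d\lesssim|B|$. Its product is therefore the exit orbit $\Gamma_k$. The time shift is fixed by the condition that $|B|$ first equals $s$ at $t=0$. Thus the product does not depend on the subsequence, and \eqref{eq:main2} holds with $t_k^\alpha=t_2$, up to a constant shift.

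Let $k+1<K$ and fix $t_*>0$. On $[t_2,t_2+t_*]$ we apply Lemma~\ref{lem:split}(c) with rank $k+1$, taking for $\cC$ the balanced factorizations of $\Gamma_k([0,t_*])$. In parallel frames the $(k+1)$-tail changes by $O(\alpha^{L-1}+\alpha^2)=o(\alpha)$. Since $W_\alpha(t_2+\cdot)\to\Gamma_k$ in $C^1$, the transport of the outer frames converges to the transport along $\Gamma_k|_{[0,t_*]}$.

Hence at time $t_2+t_*$, and in the limit $\alpha\to0$, all errors in $(\mathrm H_{k+1})$ are bounded by $O(\eta_R+s)$ plus the contributions of the two omitted ends of $\Gamma_k$. They become arbitrarily small if we choose $R$ large, $s$ small and then $t_*$ large. A diagonal choice gives $(\mathrm H_{k+1})$.

\medskip
\emph{Step 4: the limit $t\to\infty$.} Suppose that $\ell(Z_K)=0$. By \eqref{eq:main2}, for small $\alpha$ the flow enters any prescribed neighborhood of the compact set of balanced factorizations of $Z_K$. Lemma~\ref{lem:zero} finishes the proof.
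\end{proof}

\section{Generic Losses}\label{sec:generic}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
\emph{Almost surely $\ell$ is $r$-nondegenerate.} On $\{\ell_0>0\}$ the required properties are the same for $\ell$ and for $\log\ell=\log\ell_0+\psi$. Each point has a neighborhood $O$ and a finite index set $I$ such that the gradients $\nabla\chi_n$, $n\in I$, span $\R^{n_L\times n_0}$ on $O$. Fix the other coefficients. Then
\[
(Z,\xi_I)\mapsto(Z,\nabla\log\ell(Z))\in\M_k\times\R^{n_L\times n_0},\qquad Z\in O\cap\M_k,
\]
is a submersion. By the parametric transversality theorem, for almost every $\xi_I$ the resulting map of $Z$ is transverse to the normal bundle of $\M_k$. This says that all critical points in $O$ have invertible Hessian. The normal bundle has codimension $\dim\M_k$. The normal vectors for which $G^\perp$ is rank deficient or has a repeated singular value form a semialgebraic set of larger codimension. So this set is missed for almost every $\xi_I$. Fubini's theorem and a countable covering give the claim.

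\emph{Almost surely the path does not break off.} If $\ell_0(0)=0$, take $K=0$. Otherwise $Z_0=0$ is almost surely a plateau. For $k<r$ let $\mathcal B_k$ be the following event: $\ell$ is $r$-nondegenerate, it has a greedy path up to a plateau $Z_k$ of rank $k$, but $\Gamma=\Gamma_k$ converges neither to a zero of $\ell$ nor to a plateau of rank $k+1$. We must show that $\mathcal B_k$ has probability zero.

This event asserts the existence of finitely many points and curves subject to Borel conditions. It is thus a Souslin set, and so it is measurable. By Fubini's theorem, applied to the countably many finite index sets and rational boxes, it suffices to prove a local statement. Namely, each $\xi\in\mathcal B_k$ admits a finite set $I$ such that almost every small change of $\xi_I$ leads out of $\mathcal B_k$.

Fix $\xi\in\mathcal B_k$, and let $\mathcal N\subset\M_{k+1}$ be the null set of exceptional points in Theorem~\ref{thm:balanced}. The loss decreases strictly along $\Gamma$. Choose a rational ball $D$ containing $\Gamma(0)$ such that
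\[
\ell(\Gamma(1))<\ell<\ell(\Gamma(-1))\qquad\text{on }\overline D .
\]
We change only coefficients of functions $\chi_n$ supported in $D$. This does not affect the path up to $Z_k$, nor $\Gamma$ before time $-1$. For small changes, the new exit orbit $\tilde\Gamma$ follows the old flow from shortly before time $1$ on. So the new coefficients lie in $\mathcal B_k$ only if $\tilde\Gamma(t)\in\mathcal N$ for all $t$ near $1$. It is therefore enough to find a finite $I$ for which $(\xi_I,t)\mapsto\tilde\Gamma(t)\in\M_{k+1}$ is a submersion at the given $\xi_I$ and $t=1$.

Suppose there is none. Then some tangent vector $\nu\neq0$ at $\Gamma(1)$ is orthogonal to $\Gamma'(1)$ and to $\partial\tilde\Gamma(1)/\partial\xi_n$ for all these $n$. Transport $\nu$ backwards by the adjoint of the linearized flow. Then $\nu(t)\neq0$ and $\ip{\nu(t)}{\Gamma'(t)}=0$ for all $t$. Variation of constants and the density of the $\chi_n$ give
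\[
\int_{-1}^1\big\langle\Phi_{\Gamma(t)}\nu(t),\nabla(\ell\chi)(\Gamma(t))\big\rangle\,dt=0\qquad\text{for all }\chi\in C_c^\infty(D).
\]
The curve $\Gamma$ is embedded and $\ell>0$ on $D$. So we can let $\ell\chi$ vanish on $\Gamma$ and prescribe its gradient along $\Gamma$ to be any normal field supported near $\Gamma(0)$. It follows that $\Phi_{\Gamma(0)}\nu(0)$ is a multiple of $\Gamma'(0)$. Then $\ip{\nu(0)}{\Phi_{\Gamma(0)}\nu(0)}=0$, which contradicts the positivity of $\Phi_{\Gamma(0)}$ on the tangent space.
\end{proof}

\section{Summary and Future Directions}\label{sec:summary}

For a generic loss and depth at least three, gradient flow with vanishing random initialization raises the rank one step at a time. In matrix sensing it stops at the ground truth as soon as the number of Gaussian measurements has the optimal order. Three questions are left open.

First, we do not know whether the weight in Corollary~\ref{cor:rip} can be dropped for almost every operator $\A$. By Theorem~\ref{thm:main} it would suffice to show that the greedy path does not break off. Our proof of this uses perturbations localized along an orbit, which the finite-dimensional family of square losses does not offer.

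Second, the results are asymptotic. They do not say how small $\alpha$ must be in terms of the dimension, and the training time $\alpha^{2-L}$ makes this a relevant question.

Third, it would be useful to treat gradient descent with a step size independent of $\alpha$. The conservation laws behind Lemma~\ref{lem:split} then hold only approximately.

\appendix

\section{Appendix}\label{sec:appendix}

Both proofs use the following inequality. If $Z$ has rank $n$, $G$ is normal at $Z$, and $\rank W\leq n$, then
\begin{equation}\label{eq:EY}
\ip G{W-Z}\leq\frac{\|G\|}{2\sigma_n(Z)}\,|W-Z|^2 .
\end{equation}
Indeed, for $G\neq0$ and $a=\sigma_n(Z)/\|G\|$, the matrix $Z$ is a best rank-$n$ approximation of $Z+aG$. Expanding $|aG|^2\leq|Z+aG-W|^2$ gives \eqref{eq:EY}.

\subsection{Recovery under restricted isometry}

\begin{proof}[Proof of Corollary~\ref{cor:rip}]
By restricted isometry, Theorem~\ref{thm:generic} applies, and $X$ is the only zero of $\ell$ of rank at most $r$. In view of Theorem~\ref{thm:main}, it suffices to exclude that the greedy path ends at a plateau $Z$ of rank $r$. Such a $Z$ differs from $X$, since $G(X)=0$.

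Put $D=Z-X$, $G=G(Z)$ and $\delta=(\delta_{2r}+1/3)/2$. From $\ell(Z)\leq\ell(0)$ we get $|\A D|+|D|\lesssim|y|$. At $Z$,
\begin{align*}
\ip{\nabla\ell}D&=e^\psi|\A D|^2\big(1+\tfrac12\ip{\nabla\psi}D\big),\\
\nabla^2\ell[E,E]&=e^\psi\Big(|\A E|^2+2\ip{\A D}{\A E}\ip{\nabla\psi}E+\tfrac12|\A D|^2\big(\nabla^2\psi[E,E]+\ip{\nabla\psi}E^2\big)\Big).
\end{align*}
By the choice of $\varepsilon$, the first quantity is at least $(1-\delta)|D|^2$. For $\rank E\leq2$ the second is at most $(1+\delta)|E|^2$.

Let $wuv^\T$ be the smallest singular component of $Z$, and let $\tilde u,\tilde v$ be top singular vectors of $G$. Replace this component by $w(u+t\tilde u)(v+t\tilde v)^\T$. The rank stays $r$, and the loss changes by at most $t^2w((1+\delta)w-\|G\|)+o(t^2)$. As $Z$ is a local minimizer, $\|G\|\leq(1+\delta)w$. Now \eqref{eq:EY} gives
\[
(1-\delta)|D|^2\leq\ip G{X-Z}\leq\tfrac12(1+\delta)|D|^2,
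\]
which is impossible for $\delta<1/3$ and $D\neq0$.
\end{proof}

\subsection{The unweighted square loss}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Let $\delta=\delta_{2r+1}<1/6$ and $\beta=1+\delta$. We argue by induction. Suppose that the greedy path has reached $Z_k\in\M_k$ with $k<r$. Suppose also that $Z_k$ minimizes $\ell$ among matrices of rank at most $k$, that its Hessian is positive definite, and that $\mu:=\|G(Z_k)\|<\sigma_k(Z_k)$. For $k=0$ there is nothing to assume.

\emph{The matrix $Z_k$ is a plateau.} Put $\tau=|X-\pi_kX|$, so that $\sigma_{k+1}\leq\tau$ and $\sigma_{k+1}-\sigma_{k+2}>6\delta\tau$. Let $W$ be a critical point on $\M_k$ or $\M_{k+1}$ with $\ell(W)\leq\ell(Z_k)$. Since $\ell(Z_k)\leq\ell(\pi_kX)$, we have $|X-W|\leq2\tau$. Polarizing the restricted isometry property gives
\begin{equation}\label{eq:weyl}
\|W+G(W)-X\|=\|(\A^*\A-I)(X-W)\|\leq2\delta\tau .
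\end{equation}
As $G(W)$ is normal at $W$, the nonzero singular values of $W+G(W)$ are those of $W$ together with those of $G(W)$. For $W=Z_k$, Weyl's inequality yields
\[
\mu\geq\sigma_{k+1}-2\delta\tau>\sigma_{k+2}+2\delta\tau\geq\sigma_2(G(Z_k)).
\]

\emph{The exit orbit gains at least $\mu^2/(2\beta)$.} Along $\Gamma=\Gamma_k$ put $D=\ell(Z_k)-\ell(\Gamma)$ and $w=\sigma_{k+1}(\Gamma)$. The function $w$ is locally Lipschitz. At almost every time there is a singular pair $u,v$ belonging to $w$ such that, with $g=u^\T G(\Gamma)v$,
\[
w'=Lw^{2-2/L}g,\qquad D'=\ip G{\Phi_\Gamma G}\geq gw' .
\]
The matrix $\Gamma-wuv^\T$ has rank $k$. Hence $\ell(Z_k)\leq\ell(\Gamma)+wg+\beta w^2/2$, that is,
\begin{equation}\label{eq:remove}
g\geq D/w-\beta w/2 .
\end{equation}
As $t\to-\infty$ we have $w\to0$ and $g\to\mu$, and so $\liminf D/w\geq\mu$. Let $(-\infty,t_*)$ be the maximal interval on which $D>\beta w^2/2$. There $w'>0$ by \eqref{eq:remove}, and
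\[
\Big(\frac Dw+\frac{\beta w}2\Big)'\geq\frac{w'}w\Big(g-\frac Dw+\frac{\beta w}2\Big)\geq0 .
\]
Thus $D/w+\beta w/2\geq\mu$ on this interval. Moreover $D-\beta w^2/2\to0$ as $t\to t_*$. If $t_*=\infty$, this follows from \eqref{eq:remove}, because the orbit is bounded and its limit points are critical, so that $g\to0$. In the limit $t\to t_*$ we get $\beta w\geq\mu$ and $D\geq\mu^2/(2\beta)$.

\emph{The limit is the global minimizer.} Let $W$ be a limit point of $\Gamma$ as $t\to\infty$. Then $\ell(W)\leq\ell(Z_k)-\mu^2/(2\beta)$. So $W$ has rank $k+1$ and is critical on $\M_{k+1}$. Inequality \eqref{eq:remove} at $W$, where $g=0$, shows that $w=\sigma_{k+1}(W)\geq\mu/\beta$. With \eqref{eq:weyl},
\[
(1-\delta)w\geq(1-2\delta)\mu\geq\sigma_{k+1}-4\delta\tau>\sigma_{k+2}+2\delta\tau\geq\sigma_{k+2}(W+G(W)).
\]
So $W$ carries the $k+1$ largest singular values of $W+G(W)$, and $\|G(W)\|<(1-\delta)w$. For $\rank\tilde W\leq k+1$, inequality \eqref{eq:EY} now gives
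\[
\ell(\tilde W)-\ell(W)=\tfrac12|\A(\tilde W-W)|^2-\ip{G(W)}{\tilde W-W}\geq\tfrac12\Big(1-\delta-\frac{\|G(W)\|}w\Big)|\tilde W-W|^2 .
\]
Hence $W$ is the unique minimizer of rank at most $k+1$, and its Hessian is positive definite. So $\Gamma$ converges to $Z_{k+1}=W$, and the induction continues. It ends with $Z_r=X$, and Theorem~\ref{thm:main} gives \eqref{eq:recovery}.
\end{proof}

\end{document}
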